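\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand{\pt}{\partial_t}
\newcommand{\px}{\partial_x}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{rmrk}[thrm]{Remark}
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{crllr}[thrm]{Corollary}
\newtheorem{prpstn}[thrm]{Proposition}

\begin{document}
\title{\bf Small-Time Global Controllability of the Korteweg-de Vries
Equation on a Periodic Domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Korteweg-de Vries equation on the circle $\T$ with a
mass-conserving control supported in an arbitrary nonempty open set.
Laurent, Rosier and Zhang proved that this system is globally exactly
controllable in $H^s(\T)$, $s\ge0$, in a time that depends on the size of the
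data, and asked whether this dependence can be removed. We show that global
exact controllability holds in \emph{every} positive time and for
\emph{every} $s\ge-1$, the whole range in which the uncontrolled equation is
well-posed. The state is moved into the control region by the phase shifts
of a train of fast solitons. Data below $L^2$ are first regularized by a
time-varying feedback law, analyzed through the Gardner transform. As a
consequence, the equation on a bounded interval with three boundary controls
is globally exactly controllable in arbitrarily small time.
\end{abstract}

\section{Introduction}

The Korteweg-de Vries (KdV) equation
\begin{equation}\label{kdv}
\pt u+u\px u+\px^3u=0
\end{equation}
describes long waves of small amplitude travelling in one direction. On
$\T=\R/2\pi\Z$, its Cauchy problem is well-posed in $H^s(\T)$ for $s\ge0$ by
the work of Bourgain \cite{B}, for $s>-\frac12$ by that of Kenig, Ponce and
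Vega \cite{KPV}, and for $s\ge-1$ by that of Kappeler and Topalov \cite{KT}
(see also \cite{KV}). It is ill-posed for $s<-1$ \cite{Mo}.

Fix a smooth function $g\ge0$ on $\T$ with $\int_\T g\,dx=1$, and let
$\omega=\{g>0\}$. We are concerned with the control system
\begin{equation}\label{sys}
\pt u+u\px u+\px^3u=Gh,\qquad
Gh:=g\Big(h-\int_\T g(y)h(y,t)\,dy\Big).
\end{equation}
All functions are real-valued. The force $Gh$ acts only in $\omega$ and
preserves the mean value $[u]=\frac1{2\pi}\int_\T u\,dx$. We say that $h$
\emph{steers $u_0$ to $u_1$ in time $T$} if \eqref{sys} has a solution with
$u(\cdot,0)=u_0$ and $u(\cdot,T)=u_1$.

Two results are known on the exact controllability of \eqref{sys}. The first
is due to Russell and Zhang \cite{RZ}, the second to Laurent, Rosier and Zhang
\cite{LRZ}.

\medskip\noindent{\bf Theorem A:} {\em For $s\ge0$ and $T>0$, any two
sufficiently small states in $H^s(\T)$ with the same mean can be joined in
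time $T$ by a control in $L^2(0,T;H^s(\T))$.}

\medskip\noindent{\bf Theorem B:} {\em For $s\ge0$, $R>0$ and a prescribed
mean, there is a time $T$, depending on $R$, in which any two states of norm
at most $R$ in $H^s(\T)$ with that mean can be joined by a control in
$L^2(0,T;H^s(\T))$.}

\medskip
Theorem B is obtained by damping the solution until Theorem A applies, and
this takes a long time when the data are large. More recently, Niu, Wang and
Xiang \cite{NWX} extended Theorem A, for $s=0$, to measurable control regions,
and Chen, Xiang, Zhang and Zhao \cite{CXZZ} proved stabilization along
trajectories for the weakly damped equation. To our knowledge, the following
two questions have remained open. The first is posed in
\cite[Remark 1.5]{LRZ}.

\medskip\noindent{\bf Question 1:} \emph{Can the control time be chosen
independently of the size of the data?}

\medskip\noindent{\bf Question 2:} \emph{Does exact controllability hold in
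the whole range $s\ge-1$?}

\medskip
Our main result answers both.

\begin{thrm}\label{main}
Let $s\ge-1$ and $T>0$. For all $u_0,u_1\in H^s(\T)$ with $[u_0]=[u_1]$, there
is a control $h\in L^2(0,T;H^s(\T))$ for which \eqref{sys} has a solution
$u\in C([0,T];H^s(\T))$ with
\[u(\cdot,0)=u_0,\qquad u(\cdot,T)=u_1.\]
More precisely:
\begin{itemize}
\item[(i)] If $s\ge0$, then $u$ is the unique solution in the Bourgain space of
Section \ref{bourgain}, and
\[\|h\|_{L^2(0,T;H^s(\T))}\le C(1+\|u_0\|_s+\|u_1\|_s)^d,\]
where $C$ and $d$ depend only on $s$, $T$, $g$ and $[u_0]$.
\item[(ii)] If $-1\le s<0$, then on every compact interval $I\subset(0,T)$ we
have $h\in L^2(I;L^2(\T))$, and $u\in C(I;L^2(\T))$ is a solution in the
Bourgain space of index $0$.
\end{itemize}
\end{thrm}

\begin{rmrk}\rm
For $s<0$, part (ii) gives the product $u\px u$ its usual meaning for $0<t<T$,
and the two end states are attained in the norm of $H^s(\T)$. In this range the
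theorem asserts the existence of a controlled trajectory. We do not prove that
the forced Cauchy problem is well-posed in $H^{-1}(\T)$, nor do we bound the
cost of the control.
\end{rmrk}

The proof has two parts. The first uses the phase shift in a soliton
collision: a soliton of speed $4\kappa^2$ displaces a slower wave by about
$2/\kappa$. The control can emit such a soliton from one side of $\omega$ and
absorb it on the other. After $O(\kappa)$ repetitions the state has been
translated by any prescribed amount, while the elapsed time tends to $0$ as
$\kappa\to\infty$. Each piece of the state can thus be brought into $\omega$
and removed there. The collisions are described exactly by the
B\"acklund-Darboux transformation \cite{WE}. The closest earlier work is that
of Gagnon \cite{Ga}, who used trains of fast solitons, starting from rest, to
move fluid particles out of an interval in small time. Here the solitons move
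an arbitrary large solution.

The second part takes a state in $H^s(\T)$, $-1\le s<0$, to a smooth one. We
damp the high frequencies and measure the effect with the Gardner transform
\cite{Mi,MGK}. The use of conserved quantities with a large parameter to
measure high-frequency tails comes from Killip, Vi\c{s}an and Zhang \cite{KVZ},
and the local conservation law \eqref{flux} below is a form of the one used by
Killip and Vi\c{s}an \cite{KV}. We turn it into an observability inequality.
The frequency thresholds vary along a sequence of time intervals, in the spirit
of Lebeau and Robbiano \cite{LR}.

\medskip
The paper is organized in the following way.

\smallskip
- Section 2 treats the linear system.

\smallskip
- Section 3 collects the facts we need on Bourgain spaces and on the Gardner
transform.

\smallskip
- Section 4 contains the soliton construction and proves Theorem \ref{main} for
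$s\ge0$.

\smallskip
- Section 5 constructs the time-varying feedback law and proves Theorem
\ref{main} for $-1\le s<0$.

\medskip
We close with a consequence for the boundary control system
\begin{equation}\label{bdry}
\left\{\begin{array}{l}
y_t+y_x+yy_x+y_{xxx}=0,\qquad x\in(0,L),\ t\in(0,T),\\[2pt]
y(0,t)=h_1(t),\quad y(L,t)=h_2(t),\quad y_x(L,t)=h_3(t).
\end{array}\right.
\end{equation}
Its local controllability goes back to Rosier \cite{R} and Zhang \cite{Z}.
Chapouly \cite{Ch} obtained global controllability in small time with an
additional control $a(t)$ acting on the whole interval. The same question with
boundary controls alone is stated as an open problem in \cite{Ga}.

\begin{crllr}\label{cor}
Let $L,T>0$ and $y_0,y_1\in L^2(0,L)$. There are $h_1,h_2\in H^{1/3}(0,T)$ and
$h_3\in L^2(0,T)$ for which \eqref{bdry} has a solution
$y\in C([0,T];L^2(0,L))\cap L^2(0,T;H^1(0,L))$ with $y(\cdot,0)=y_0$ and
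$y(\cdot,T)=y_1$.
\end{crllr}

\section{Linear Systems}

Setting $q=-u/6$ and renaming the control, we rewrite \eqref{sys} as
\begin{equation}\label{q}
\pt q+\px^3q-6q\px q=Gh.
\end{equation}
From now on $\mu=[q]$, and $S(t)$ is the flow of \eqref{q} with $h=0$. We write
$\widehat q(k)$ for the coefficients of $q$ in the orthonormal Fourier basis,
$\|q\|_s^2=\sum(1+k^2)^s|\widehat q(k)|^2$, and $\ip\cdot\cdot$ for the $L^2$
pairing. The subspace of $H^s=H^s(\T)$ of functions of mean zero is $H^s_0$.
The projections on the modes $|k|>N$ and $|k|\le N$ are $P_{>N}$ and
$P_{\le N}$. The operator $G$ is self-adjoint on $L^2$, bounded on every $H^s$,
and $G1=0$. Note that
\begin{equation}\label{realize}
f=G(f/g)\quad\text{if $[f]=0$ and $f$ has compact support in $\omega$.}
\end{equation}

The function $p=q-\mu$ solves
\[\pt p+\px^3p-6\mu\px p=3\px(p^2)+Gh .\]
The left-hand side generates the group $W(t)e^{ikx}=e^{i\lambda_kt}e^{ikx}$,
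where $\lambda_k=k^3+6\mu k$.

\begin{thrm}[\cite{RZ}; see also {\cite[Theorem 2.1]{LRZ}}]\label{lin}
For $s\ge0$ and $\tau>0$ there is a bounded linear operator
$\Phi:H^s_0\to L^2(0,\tau;H^s)$ such that
$\int_0^\tau W(\tau-t)G(\Phi\phi)(t)\,dt=\phi$ for all $\phi\in H^s_0$.
\end{thrm}

High frequencies can be controlled in a short time at an explicit cost.

\begin{lmm}\label{high}
Let $s\ge0$. There is $C>0$ such that, for $0<\tau<1$ and $N\ge C\tau^{-1/2}$,
there is a linear operator $\Phi_{\tau,N}:H^s\to L^2(0,\tau;P_{>N}H^s)$ of norm
at most $C\tau^{-1/2}$ with
\[P_{>N}\int_0^\tau W(\tau-t)G(\Phi_{\tau,N}\phi)(t)\,dt=P_{>N}\phi .\]
\end{lmm}
\begin{proof}
Consider $\mathcal G=P_{>N}\int_0^\tau W(\tau-t)GW(t-\tau)\,dt$ on $P_{>N}H^s$,
and write $G=g-g\ip g\cdot$. The rank-one part contributes an operator of norm
at most $\tau\|P_{>N}g\|_s\|g\|_0\le C\tau/N$. Multiplication by $g$
contributes the diagonal $\tau/2\pi$, and off-diagonal entries bounded by
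$C|\widehat g(l-k)|/|\lambda_l-\lambda_k|$. If $N^2\ge12|\mu|$, then for
$k\ne l$ and $|k|,|l|>N$,
\[|\lambda_l-\lambda_k|\ge k^2+kl+l^2-6|\mu|\ge N^2/2 .\]
As $\widehat g$ decays rapidly, Schur's test gives
$\|\mathcal G-\tau/2\pi\|\le C(N^{-2}+\tau/N)\le\tau/4\pi$. Take
$(\Phi_{\tau,N}\phi)(t)=W(t-\tau)\mathcal G^{-1}P_{>N}\phi$.
\end{proof}

\section{Preliminaries}

\subsection{Bourgain spaces}\label{bourgain}

Let $\widetilde p(k,\xi)$ be the space-time Fourier transform of $p$, and let
$\langle\xi\rangle=(1+\xi^2)^{1/2}$. The norms of
$\langle k\rangle^s\langle\xi-\lambda_k\rangle^b\,\widetilde p(k,\xi)$ in
$\ell^2_kL^2_\xi$ and in $\ell^2_kL^1_\xi$ define the spaces $X_{b,s}$ and
$Y_{b,s}$. Put $Z_{b,s}=X_{b,s}\cap Y_{b-\frac12,s}$, and let
$Z^\tau_s\subset C([0,\tau];H^s)$ be the space of restrictions to $(0,\tau)$ of
the elements of $Z_{\frac12,s}$.

\begin{lmm}\label{xsb}
Let $s\ge0$. There are $\beta\in(0,1)$ and $C>0$ such that, for $0<\tau<1$,
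\begin{gather}
\|W(t)\phi\|_{Z^\tau_s}\le C\|\phi\|_s,\qquad
\sup_{0\le t\le\tau}\|p(t)\|_s\le C\|p\|_{Z^\tau_s},\label{x1}\\
\Big\|\int_0^tW(t-t')\px(p_1p_2)\,dt'\Big\|_{Z^\tau_s}
\le C\tau^\beta\|p_1\|_{Z^\tau_s}\|p_2\|_{Z^\tau_s}
\quad\text{if }[p_1]=[p_2]=0,\label{x2}\\
\Big\|\int_0^tW(t-t')f\,dt'\Big\|_{Z^\tau_s}
\le C\tau^{\frac12-\frac\beta4}\|f\|_{L^2(0,\tau;H^s)}.\label{x3}
\end{gather}
\end{lmm}
\begin{proof}
The estimates \eqref{x1} and \eqref{x2}, and the boundedness of the Duhamel
operator from $Z_{-\frac12,s}$ to $Z^\tau_s$, are in \cite{B,CKSTT}; see
\cite[Lemmas 3.1 and 3.3]{LRZ}. For \eqref{x3}, let $\epsilon=\beta/4$ and
extend $f$ by zero. The dual of the embedding
$H^{\frac12-\epsilon}(\R)\subset L^{1/\epsilon}(\R)$ and H\"older's inequality,
applied to each mode, give
$\|f\|_{X_{-\frac12+\epsilon,s}}\le C\tau^{\frac12-\epsilon}\|f\|_{L^2(0,\tau;H^s)}$.
By the Cauchy-Schwarz inequality,
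$X_{-\frac12+\epsilon,s}\subset Z_{-\frac12,s}$.
\end{proof}

We shall use the standard well-posedness theory that results. Let $s\ge0$,
$a\ge0$, $q_0\in H^s$ and $h\in L^2(0,T;H^s)$. The equation
\[\pt q+\px^3q-6q\px q=Gh-aGP_{>N}Gq,\qquad q(0)=q_0,\]
has a unique solution with $q-\mu\in Z^T_s$. It depends continuously on
$(q_0,h)$, and it is smooth if $q_0$ and $h$ are. See \cite{B,RZ} and
\cite[Theorem 4.1]{LRZ}; the proof of the latter uses only the boundedness of
the feedback operator on Sobolev spaces. By uniqueness, controls can be
concatenated.

\subsection{The Gardner transform}

For $\kappa\ge1$, set
\[\|q\|_{s,\kappa}^2=\sum_k(4\kappa^2+k^2)^s|\widehat q(k)|^2,\qquad
|q|_\kappa=\|q\|_{-1,\kappa},\qquad K_\pm=(2\kappa\pm\px)^{-1}.\]
Thus $|q|_\kappa=\|K_\pm q\|_0\le\|q\|_{-1}$. The kernel of $K_\pm$ is bounded
uniformly in $\kappa$, and $\sum(4\kappa^2+k^2)^{-1}\le C/\kappa$. Hence
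\begin{equation}\label{K}
\|K_\pm\|_{L^1\to L^\infty}\le C,\qquad
\|K_\pm\|_{L^1\to L^2}+\|K_\pm\|_{L^2\to L^\infty}\le C\kappa^{-1/2}.
\end{equation}
The two Gardner maps are
\[M_\pm(w)=\pm\px w+2\kappa w+w^2.\]
For $q=M_\pm(w)$, a direct computation gives the identity \cite{Mi,MGK}
\begin{equation}\label{miura}
\pt q+\px^3q-6q\px q=(2\kappa\pm\px+2w)
\big(\pt w+\px^3w-\px(6\kappa w^2+2w^3)\big).
\end{equation}

\begin{lmm}\label{gardner}
There is $c_0>0$ with the following property. If $q\in C^\infty(\T)$ and
$|q|_\kappa\le c_0\kappa^{1/2}$, the equations $M_\pm(w)=q$ have smooth periodic
solutions $w_\pm=w_\pm(q)$, depending smoothly on $q$, such that:
\begin{itemize}
\item[(i)] $\frac12|q|_\kappa\le\|w_\pm\|_0\le2|q|_\kappa$, and
\[\|w_\pm-K_\pm q\|_0\le C\kappa^{-1/2}|q|_\kappa^2,\qquad
\|w_++w_-\|_{L^\infty}\le C\kappa^{1/2}|q|_\kappa .\]
\item[(ii)] If $m\ge1$ and $\kappa\ge C_m\|q\|_m$, then
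$\kappa\|w_\pm\|_m+\|w_\pm\|_{m+1}\le C_m\|q\|_m$.
\item[(iii)] If $q$ depends smoothly on $t$ and $\pt q+\px^3q-6q\px q=f$, then
\begin{equation}\label{gard}
\pt w_\pm+\px^3w_\pm=\px(6\kappa w_\pm^2+2w_\pm^3)+F_\pm,\qquad
(2\kappa\pm\px+2w_\pm)F_\pm=f,
\end{equation}
with $\|F_\pm\|_0\le2|f|_\kappa$ and
$\|F_\pm-K_\pm f\|_0\le C\kappa^{-1/2}|q|_\kappa|f|_\kappa$.
\end{itemize}
\end{lmm}
\begin{proof}
By \eqref{K}, the map $w\mapsto K_\pm(q-w^2)$ is a contraction of the ball
$\|w\|_0\le2|q|_\kappa$ when $c_0$ is small. This gives $w_\pm$ and the $L^2$
bounds in (i). The differential equation shows that $w_\pm$ is smooth. The
linearization $2\kappa\pm\px+2w_\pm$ is invertible, again by \eqref{K}, and the
implicit function theorem gives the smooth dependence. The last bound in (i)
follows from \eqref{K} and
\[w_++w_-=4\kappa K_+K_-q-K_+(w_+^2)-K_-(w_-^2).\]
For (ii), $H^m$ is an algebra and $\|K_\pm\|_{H^m\to H^m}\le1/2\kappa$, so the
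same iteration converges in the ball $\|w\|_m\le\|q\|_m/\kappa$. Moreover
$\|K_\pm\|_{H^m\to H^{m+1}}\le1$. Finally, (iii) follows from \eqref{miura},
\eqref{K} and $F_\pm=K_\pm f-2K_\pm(w_\pm F_\pm)$.
\end{proof}

\section{Nonlinear systems}

The goal of this section is the following result. Constants may depend on $g$,
$\mu$ and the Sobolev indices.

\begin{thrm}\label{null}
Let $s\ge0$ and $T>0$. Every $q_0\in H^s$ with $[q_0]=\mu$ can be steered to the
constant $\mu$ in time $T$, with
$\|h\|_{L^2(0,T;H^s)}\le C(1+\|q_0\|_s)^d$ and $C,d$ independent of $q_0$.
\end{thrm}

If $q$ solves \eqref{q}, then $q(-x,T-t)$ solves it with $g(-x)$ in place of
$g$ and with the control $-h(-x,T-t)$. Thus Theorem \ref{null} also allows us to
steer $\mu$ to any state of mean $\mu$. Going through $\mu$ at time $T/2$, we
obtain Theorem \ref{main} for $s\ge0$.

To prove Theorem \ref{null}, we first make the state smooth, then bring it close
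to $\mu$, and finally reach $\mu$ exactly.

\subsection{High frequencies and small data}

\begin{prpstn}\label{pert}
Let $s\ge0$. There are $c,C>0$ such that the following holds for states
$q_0\in H^s$ of mean $\mu$.
\begin{itemize}
\item[(i)] Let $R\ge1$, $0<\tau\le cR^{-2/\beta}$ and $N\ge C\tau^{-1/2}$. If
$\|q_0-\mu\|_s\le R$, there is a control $h\in L^2(0,\tau;P_{>N}H^s)$, depending
continuously on $q_0$, such that
\[P_{>N}q(\tau)=0,\qquad\|q(\tau)-\mu\|_s\le CR,\qquad
\|h\|_{L^2(0,\tau;H^s)}\le C\tau^{-1/2}R.\]
\item[(ii)] For each $\tau\in(0,1)$ there is $\delta>0$ such that, if
$\|q_0-\mu\|_s\le\delta$, then $q_0$ can be steered to $\mu$ in time $\tau$ with
$\|h\|_{L^2(0,\tau;H^s)}\le1$.
\end{itemize}
\end{prpstn}
\begin{proof}
For $p\in Z^\tau_s$ of mean zero, define
\begin{gather*}
D(p)=W(t)(q_0-\mu)+3\int_0^tW(t-t')\px(p^2)\,dt',\qquad
h=-\Phi_{\tau,N}\big(D(p)(\tau)\big),\\
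\Gamma(p)=D(p)+\int_0^tW(t-t')Gh\,dt'.
\end{gather*}
Then $P_{>N}\Gamma(p)(\tau)=0$. By Lemmas \ref{high} and \ref{xsb}, in the norm
of $Z^\tau_s$,
\begin{gather*}
\|\Gamma(p)\|\le C_1\tau^{-\beta/4}(R+\tau^\beta\|p\|^2),\\
\|\Gamma(p_1)-\Gamma(p_2)\|\le
C_1\tau^{3\beta/4}(\|p_1\|+\|p_2\|)\|p_1-p_2\|.
\end{gather*}
If $8C_1^2\tau^{\beta/2}R\le1$, then $\Gamma$ is a contraction of the ball of
radius $2C_1\tau^{-\beta/4}R$. Its fixed point depends continuously on $q_0$ and
satisfies $\|D(p)\|\le CR$. This gives the bound on $h$, and then
\[\|p(\tau)\|_s\le\|D(p)(\tau)\|_s+\int_0^\tau\|Gh\|_s\,dt\le CR.\]

For (ii), which is Theorem A around the constant $\mu$, replace $\Phi_{\tau,N}$
by the operator $\Phi$ of Theorem \ref{lin}. Now $\Gamma(p)(\tau)=0$ and
$\|\Gamma(p)\|\le C_\tau(\delta+\|p\|^2)$, with the corresponding bound for
differences. For small $\delta$, the map $\Gamma$ is a contraction of the ball
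of radius $2C_\tau\delta$, and $h=O(\delta)$.
\end{proof}

\subsection{Transport by solitons}

\begin{prpstn}\label{approx}
Let $m\ge3$ be an integer. There is $C>0$ such that, if $R\ge1$ and
$\kappa\ge CR^4$, every $q_0\in C^\infty(\T)$ with $[q_0]=\mu$ and
$\|q_0\|_m\le R$ can be steered in time at most $C\kappa^{-1/2}$ to a state
$q_1$ with
\[\|q_1-\mu\|_{m-3}\le CR^2\kappa^{-1/2},\]
by a control satisfying $\sup_t\|h(t)\|_{m-3}\le C\kappa^{2m+4}$.
\end{prpstn}

Choose the origin and $\eta\in(0,1)$ so that $[-3\eta,3\eta]\subset\omega$. Let
\[U=(2\kappa+\px)(2\kappa-\px)^{-1}.\]
This operator has the symbol $\exp(2i\arctan(k/2\kappa))$. It is unitary on
every $H^s$ and approximates translation by $1/\kappa$. The next lemma describes
the passage of one soliton.

\begin{lmm}\label{soliton}
Let $m\ge3$ be an integer. There is $C>0$ such that, if $R\ge1$, $\kappa\ge CR$
and $\tau=\kappa^{-3/2}$, every $q_0\in C^\infty(\T)$ with $\|q_0\|_m\le R$ can
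be steered in time $\tau$ to a smooth state $q_1$ with
\[\|q_1\|_m\le\|q_0\|_m+CR^2\tau,\qquad\|q_1-U^2q_0\|_{m-3}\le CR^2\tau,\]
by a smooth control satisfying $\sup_t\|h(t)\|_{m-3}\le C\kappa^{2m+4}$.
\end{lmm}

\begin{proof}
\emph{Step 1: a periodic background.} Define
\[B(q)=M_+(w_-(q))=q+2\px w_-(q).\]
This map preserves the mean. From $w_-=K_-(q-w_-^2)$ we get
$B(q)=Uq+(1-U)(w_-^2)$. By Lemma \ref{gardner}(ii),
\begin{equation}\label{B}
\|B(q)-Uq\|_m\le CR^2\kappa^{-2}\qquad\text{if }\|q\|_m\le2R.
\end{equation}
Fix a smooth function $b\ge0$ on $\T$, supported in $(-\eta,\eta)$, with
$\int_\T b\,dx=1$. Let
\[Q(t)=S(t)\big(B(q_0)+\kappa^{-2}b\big),\qquad0\le t\le\tau.\]
The classical energy estimate $\frac d{dt}\|Q\|_m\le C\|Q\|_m^2$, the equation
and \eqref{B} yield
\begin{equation}\label{Q}
\|Q(t)\|_m\le\|q_0\|_m+CR^2\tau\le2R,\qquad
\|Q(t)-Uq_0\|_{m-3}\le CR^2\tau .
\end{equation}
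Set
\[r_+=\kappa+w_+(Q),\qquad r_-=-\kappa-w_-(Q),\qquad\Delta=r_+-r_- .\]
By Lemma \ref{gardner}(ii), we may assume that $|Q|\le\kappa^2$ and that
$w_\pm(Q)$ and $w_-(q_0)$ are bounded by $\kappa/4$. In particular
$3\kappa/2\le\Delta\le3\kappa$. By the definition of $w_\pm$ and by \eqref{gard}
with $f=0$, both $r_+$ and $r_-$ solve
\begin{equation}\label{ric}
\px r+r^2=Q+\kappa^2,\qquad\pt r+\px^3r=6(r^2-\kappa^2)\px r .
\end{equation}
Given the first of these equations, the second is equivalent to
\begin{equation}\label{ric2}
\pt r=\px\big(2(Q-2\kappa^2)r-\px Q\big).
\end{equation}

\emph{Step 2: adding a soliton.} View all functions as defined for $x\in\R$. By
\eqref{ric2}, there are positive functions $\psi_\pm$ on $\R\times[0,\tau]$ with
$\psi_\pm(\pi,0)=1$ and
\[\px\log\psi_\pm=r_\pm,\qquad
\pt\log\psi_\pm=2(Q-2\kappa^2)r_\pm-\px Q .\]
They solve the linear system
\[\px^2\psi=(Q+\kappa^2)\psi,\qquad
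\pt\psi=2(Q-2\kappa^2)\px\psi-(\px Q)\psi .\]
So does $\psi=\alpha\psi_++(1-\alpha)\psi_-$, for any $\alpha\in(0,1)$.
Therefore $r=\px\log\psi$ satisfies \eqref{ric} and \eqref{ric2}. By
\eqref{miura}, the function
\[V=M_-(r-\kappa)=Q-2\px r\]
solves $\pt V+\px^3V-6V\px V=0$ on $\R\times[0,\tau]$. Put
\[\theta=\log\frac{\alpha\psi_+}{(1-\alpha)\psi_-},\qquad
\sigma(\theta)=\frac1{1+e^{-\theta}} .\]
Then $r=r_-+\Delta\sigma(\theta)$, and so
\begin{equation}\label{V}
V=B(Q)-2\px\big(\Delta\sigma(\theta)\big),\qquad\px\theta=\Delta,\qquad
\pt\theta=2(Q-2\kappa^2)\Delta\le-3\kappa^3 .
\end{equation}
We have $\|\Delta\|_{m+1}\le C\kappa$ and
$|\sigma^{(j)}(\theta)|\le C_j\min(1,e^\theta)$ for $j\ge0$. It follows that
\begin{equation}\label{Vest}
\|V(t)-B(Q(t))\|_{H^m(0,2\pi)}
\le C\kappa^{m+2}\min\Big(1,\max_{0\le x\le2\pi}e^{\theta(x,t)}\Big).
\end{equation}

\emph{Step 3: matching the initial state.} We choose $\alpha$ so that $V(0)=q_0$
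exactly on $[\eta,2\pi-\eta]$. The function $\rho=\kappa+w_-(q_0)$ satisfies
\[-\rho'+\rho^2-\kappa^2=q_0,\qquad\rho'+\rho^2-\kappa^2=B(q_0).\]
Hence the periodic function $z=r_+(\cdot,0)-\rho$ solves
$z'+\gamma z=\kappa^{-2}b$, where $\gamma=r_+(\cdot,0)+\rho$ takes values in
$[\kappa,3\kappa]$. Thus
\[z(x)=\kappa^{-2}\int_0^\infty\exp\Big(-\int_{x-y}^x\gamma\Big)b(x-y)\,dy
\ge\kappa^{-2}e^{-6\pi\kappa}.\]
This lower bound is the reason for adding $\kappa^{-2}b$ in Step 1. Since also
$\rho>0>r_-$, we can define $\alpha\in(0,1)$ by
\[1-\alpha=\frac{z(\pi)}{\Delta(\pi,0)}\ge\tfrac13\kappa^{-3}e^{-6\pi\kappa}.\]
Then $r(\pi,0)=\rho(\pi)$. On $[\eta,2\pi-\eta]$, where $b=0$, the functions
$r(\cdot,0)$ and $\rho$ solve the same Riccati equation. They coincide there,
and hence so do $V(0)$ and $q_0$.

Furthermore $\theta(\pi,0)\le C\kappa$. By \eqref{V}, for $0\le x\le2\pi$ and
large $\kappa$,
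\[\theta(x,\tau)\le C\kappa-3\kappa^3\tau\le-\kappa^{3/2}.\]
In other words, the soliton has crossed the interval. Now \eqref{Vest} gives
\begin{equation}\label{end}
\|V(\tau)-B(Q(\tau))\|_{H^m(0,2\pi)}\le C\kappa^{-2}.
\end{equation}

\emph{Step 4: the control.} Let $\chi\in C_0^\infty((\eta,2\pi-\eta))$ equal $1$
on $[2\eta,2\pi-2\eta]$. Define on $\T\times[0,\tau]$
\[q(t)=\chi V(t)+(1-\chi)\Big(\big(1-\tfrac t\tau\big)q_0
+\tfrac t\tau B(Q(\tau))\Big)+c(t)b,\]
where $c(t)$ is determined by $[q(t)]=[q_0]$. By Step 3, $c(0)=0$ and
$q(0)=q_0$. The function $f=\pt q+\px^3q-6q\px q$ is smooth, has mean zero, and
is supported in $[-2\eta,2\eta]$. By \eqref{realize}, $f=Gh$ with $h=f/g$. By
\eqref{Vest} and the equation for $V$, we have $\|q\|_m\le C\kappa^{m+2}$ and
$\|\pt q\|_{m-3}\le C\kappa^{2m+4}$. This gives the bound on $h$.

Finally,
\[q(\tau)=B(Q(\tau))+\chi\big(V(\tau)-B(Q(\tau))\big)+c(\tau)b .\]
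Since $\int_\T B(Q(\tau))\,dx=\int_\T q_0\,dx+\kappa^{-2}$, \eqref{end} implies
$|c(\tau)|\le C\kappa^{-2}$. With \eqref{B} we obtain
$\|q(\tau)-UQ(\tau)\|_m\le CR^2\kappa^{-2}$, and \eqref{Q} gives the two
estimates on $q_1=q(\tau)$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{approx}:}
We combine two operations, each acting on smooth states whose $H^m$ norm is
$O(R)$. As before, $\tau=\kappa^{-3/2}$.

\emph{Translation.} Let $a\in[0,2\pi]$. Starting from such a state $q$, apply
Lemma \ref{soliton} $n=\lfloor a\kappa/2\rfloor$ times. This takes time at most
$\pi\kappa^{-1/2}$. By induction, the $H^m$ norm increases by at most
$CR^2n\tau\le1$, so that the lemma applies at each step. As $U$ is unitary, the
final state is within $CR^2\kappa^{-1/2}$ of $U^{2n}q$ in $H^{m-3}$. Moreover
\[\big|4n\arctan(k/2\kappa)-ak\big|\le C(|k|/\kappa+|k|^3/\kappa^2).\]
So the final state is within $CR^2\kappa^{-1/2}$ of $q(\cdot+a)$ in $H^{m-3}$.

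\emph{Subtraction.} Let $\varphi$ be smooth, of mean zero and supported in
$(-\eta,\eta)$, with $\|\varphi\|_m\le CR$. The function
$S(t)q-(t/\tau)\varphi$ solves the equation with a force of mean zero supported
in $(-\eta,\eta)$. By \eqref{realize} it is a controlled trajectory, with
$\|h\|_{m-3}\le C(R/\tau+R^2)$. At time $\tau$ its $H^m$ norm is $O(R)$, and it
is within $CR^2\tau$ of $q-\varphi$ in $H^{m-3}$.

Now fix a smooth partition of unity $\chi_1,\dots,\chi_\ell$ on $\T$, with
$\chi_i$ supported in $(x_i-\eta,x_i+\eta)$. Let $\Theta$ be the primitive of
$q_0-\mu$ of mean zero, and put $\varphi_i=\px(\chi_i\Theta)$. Then
\[q_0=\mu+\sum_{i=1}^\ell\varphi_i,\qquad[\varphi_i]=0,\qquad
\|\varphi_i\|_m\le CR .\]
Set $x_0=0$. For $i=1,\dots,\ell$, translate by $x_i-x_{i-1}$ (mod $2\pi$), and
then subtract $\varphi_i(\cdot+x_i)$. After the $i$th stage, the state has $H^m$
norm $O(R)$ and lies within $CR^2\kappa^{-1/2}$ of
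$\mu+\sum_{j>i}\varphi_j(\cdot+x_i)$ in $H^{m-3}$. Since $\ell$ depends only on
$g$, the case $i=\ell$ proves the proposition.\qed

\medskip
\noindent{\bf Proof of Theorem \ref{null}:}
As $\mu$ is an equilibrium, it suffices to reach it by time $T$, and we may
assume $T<1$. Let $R=1+\|q_0\|_s$, and fix an integer $m\ge s+3$. Apply
Proposition \ref{pert}(i) with $\tau=\min(T/3,cR^{-2/\beta})$ and
$N=C\tau^{-1/2}$. We reach a trigonometric polynomial whose $H^m$ norm is at
most $R'=CN^mR$.

Let $\delta$ be given by Proposition \ref{pert}(ii) for the time $T/3$. Apply
Proposition \ref{approx} with $\kappa=C'R'^4$, where $C'$ is large in terms of
$T$ and $\delta$. In time at most $T/3$ we reach a state within $\delta$ of
$\mu$ in $H^s$. Proposition \ref{pert}(ii) steers this state to $\mu$. The
numbers $\tau^{-1}$ and $\kappa$ are bounded by a polynomial in $R$, and hence
so is the cost.\qed

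\medskip
\noindent{\bf Proof of Corollary \ref{cor}:}
We recall some facts on \eqref{bdry} with $h_1=h_2=h_3=0$ \cite{R,BSZ}. For
$j=0,1,2,3$, data in $H^j(0,L)$ that satisfy the boundary conditions meaningful
in that space give a unique solution
$z\in C([0,T];H^j(0,L))\cap L^2(0,T;H^{j+1}(0,L))$. Restarting three times at
suitable small times, we see that $z\in C((0,T];H^3(0,L))$ for data in
$L^2(0,L)$. The identity $\frac d{dt}\int_0^Lz^2dx=-z_x(0,t)^2$ gives
$z_x(0,\cdot)\in L^2(0,T)$.

Let $z^0$ and $z^1$ be these solutions for the data $y_0$ and $y_1(L-\cdot)$.
Take $y=z^0$ for $t\le T/3$, and $y(x,t)=z^1(L-x,T-t)$ for $t\ge2T/3$. It
remains to join two states in $H^3(0,L)$. The change of unknown
$u(x,t)=L^2(1+y(Lx,L^3t))$ turns the equation into \eqref{kdv} on
$(0,1)\subset\T$. Extend the two transformed states to $H^3_0(\T)$, and apply
Theorem \ref{main} with $s=3$ and $g$ supported in $(2,3)$. Restricting to
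$(0,1)$ and changing back, we obtain $y$ on $[T/3,2T/3]$.

On this time interval, $y$ is continuous with values in $H^3(0,L)$ and $C^1$
with values in $L^2(0,L)$. By interpolation, it is H\"older continuous of order
$2/3$ with values in $H^1(0,L)$. Define $h_1,h_2,h_3$ as the traces of $y$. Then
$h_1$ and $h_2$ vanish outside $(T/3,2T/3)$ and belong to
$C^{0,2/3}([0,T])\subset H^{1/3}(0,T)$, while $h_3\in L^2(0,T)$.\qed

\section{Time-varying feedback law and rough data}

Throughout this section $-1\le s<0$. We prove that a rough state can be made
smooth in an arbitrarily short time.

\begin{thrm}\label{rough}
Let $q_0\in H^s$ and $0<T<1$. There are $h\in L^2(0,T;H^s)$ and
$q\in C([0,T];H^s)$ such that $q(0)=q_0$ and $q(T)$ is a trigonometric
polynomial. For every $t\in(0,T)$, we have $h\in L^2(t,T;L^2)$, and $q$ solves
\eqref{q} on $[t,T]$ in the Bourgain space of index $0$.
\end{thrm}

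Together with Theorem \ref{null} in $L^2$, this steers $q_0$ to $\mu$ in any
positive time. Time reversal then gives Theorem \ref{main} for $-1\le s<0$.

\subsection{A priori estimates and observability}

For $\kappa\ge1$, let $\nu_\kappa$ be the measure $\varkappa^{2s+1}d\varkappa$
on $[\kappa,\infty)$ if $s>-1$, and the unit mass at $\kappa$ if $s=-1$. With
constants depending only on $s$,
\begin{equation}\label{nu}
\int|q|_\varkappa^2\,d\nu_\kappa(\varkappa)\approx\|q\|_{s,\kappa}^2,\qquad
\int\varkappa^{-2}\,d\nu_\kappa(\varkappa)\approx\kappa^{2s}.
\end{equation}
The operator $G$ is bounded for $\|\cdot\|_{1,\kappa}$, uniformly in $\kappa$.
By duality and \eqref{nu}, the same is true for $|\cdot|_\kappa$ and for
$\|\cdot\|_{s,\kappa}$. Note also that $\|q\|_{s,\kappa}$ decreases to $0$ as
$\kappa\to\infty$, for each $q\in H^s$.

We consider solutions of \eqref{q} on an interval $[0,T]$, $T\le1$, with
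$q(0)\in L^2$, $h\in L^2(0,T;L^2)$ and
\begin{equation}\label{H}
\|q(0)\|_{-1}\le R,\qquad\int_0^T\|h\|_{-1}\,dt\le1 .
\end{equation}
From now on constants may depend on $R$, but not on $T$ or on any stronger norm
of $q$ or $h$.

\begin{lmm}\label{apriori}
There are $\kappa_0\ge1$ and $C>0$ such that, under \eqref{H}, for
$\kappa\ge\kappa_0$, $t\in[0,T]$, $\zeta\in C^\infty(\T)$ and any interval
$I\subset[0,T]$,
\begin{gather}
\|q(t)\|_{-1}\le C,\qquad
\|q(t)\|_{s,\kappa}\le C\Big(\|q(0)\|_{s,\kappa}+\int_0^t\|h\|_s\,dt'\Big),
\label{a1}\\
|\ip{q(t)-q(0)}\zeta|\le
C_\zeta\Big(|q(0)|_\kappa+\kappa^2t+\int_0^t\|h\|_{-1}\,dt'\Big),\label{a2}\\
\int_I|q|_\kappa^2\,dt\le C\int_I|Gq|_\kappa^2\,dt+C\kappa^{-2}.\label{obs}
\end{gather}
\end{lmm}
\begin{proof}
By continuous dependence in $L^2$, we may assume that $q$ and $h$ are smooth.
Let $f=Gh$. As long as $|q|_\kappa\le c_0\kappa^{1/2}$, \eqref{gard} gives
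\begin{equation}\label{en}
\frac d{dt}\|w_\pm\|_0^2=2\ip{F_\pm}{w_\pm},
\end{equation}
and hence, by Lemma \ref{gardner},
\begin{equation}\label{a0}
|q(t)|_\kappa\le4|q(0)|_\kappa+4\int_0^t|f|_\kappa\,dt'\le C .
\end{equation}
If $\kappa_0$ is large, a continuity argument shows that \eqref{a0} holds on
$[0,T]$ for all $\kappa\ge\kappa_0$. Taking $\kappa=\kappa_0$ gives the first
bound in \eqref{a1}. The second follows from \eqref{a0}, \eqref{nu} and
Minkowski's inequality.

Now average the two equations \eqref{gard}. With $v=\frac12(w_++w_-)$ and
$F=\frac12(F_++F_-)$, we get
\begin{equation}\label{flux}
\pt v+\px^3v=\px j+F,\qquad j=3\kappa(w_+^2+w_-^2)+w_+^3+w_-^3 .
\end{equation}
The cubes cannot be estimated separately at this regularity. Their sum, however,
is $2v(w_+^2-w_+w_-+w_-^2)$, and $\|v\|_{L^\infty}\le C\kappa^{1/2}$ by Lemma
\ref{gardner}(i). After increasing $\kappa_0$, we therefore have pointwise
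\begin{equation}\label{pos}
2\kappa(w_+^2+w_-^2)\le j\le4\kappa(w_+^2+w_-^2).
\end{equation}
Testing $M_\pm(w_\pm)=q$ and $(2\kappa\pm\px+2w_\pm)F_\pm=f$ against $\zeta$, and
using \eqref{a0} and \eqref{a1}, gives
\begin{equation}\label{test}
|\ip{2\kappa v-q}\zeta|\le C_\zeta|q|_\kappa,\qquad
|\ip v\zeta|\le\frac{C_\zeta}\kappa,\qquad
|\ip F\zeta|\le\frac{C_\zeta}\kappa\|h\|_{-1}.
\end{equation}
By \eqref{flux},
\begin{equation}\label{weak}
\frac d{dt}\ip v\zeta=\ip v{\zeta'''}-\ip j{\zeta'}+\ip F\zeta .
\end{equation}
Since $\|j\|_{L^1}\le C\kappa$, we obtain
$|\frac d{dt}\ip{2\kappa v}\zeta|\le C_\zeta(\kappa^2+\|h\|_{-1})$. With
\eqref{test} and \eqref{a0}, this proves \eqref{a2}.

To prove \eqref{obs}, choose a periodic $\zeta$ with
$\zeta'=1-2\pi g^2/\|g\|_0^2$. Integrating \eqref{weak} over $I$ and using
\eqref{test}, we find $|\int_I\ip j{\zeta'}dt|\le C/\kappa$. By \eqref{pos},
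\[\int_I|q|_\kappa^2\,dt\le
C\int_I\big(\|gw_+\|_0^2+\|gw_-\|_0^2\big)\,dt+C\kappa^{-2}.\]
We have $gK_\pm=K_\pm g\pm K_\pm g'K_\pm$ and $gq=Gq+\ip gq\,g$. Lemma
\ref{gardner}(i), \eqref{a0} and \eqref{a1} then give
\[\|gw_\pm\|_0\le|Gq|_\kappa+C\kappa^{-1}+C\kappa^{-1/2}|q|_\kappa .\]
The contribution of the last term is absorbed by the left-hand side when
$\kappa_0$ is large.
\end{proof}

\subsection{Damping of high frequencies}

We use the feedback law
\begin{equation}\label{fb}
h=-a(t)P_{>N(t)}Gq,
\end{equation}
where $a(t)\ge0$ and $N(t)\ge\kappa_0$ are piecewise constant. The essential
point of the next lemma is that its constants do not depend on $a$ or $N$.

\begin{lmm}\label{damp}
Let $q$ solve \eqref{q}, \eqref{fb} with $q(0)$ smooth, and assume \eqref{H}.
For $t'\le t$ and $\kappa\ge\kappa_0$,
\begin{equation}\label{mono}
\|q(t)\|_{s,\kappa}^2\le C\big(\|q(t')\|_{s,\kappa}^2+\kappa^{2s}\big).
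\end{equation}
If $a$ and $N$ are constant on $(t',t)$, then
\begin{equation}\label{cost}
\int_{t'}^t\|h\|_s^2\le Ca\big(\|q(t')\|_{s,N}^2+N^{2s}\big).
\end{equation}
If moreover $t-t'=\sigma$ and $a=A/\sigma$ with $A\ge1$, then for all
$\Lambda\ge1$,
\begin{align}
\|q(t)\|_{s,\Lambda N}^2&\le C(A^{-1}+\Lambda^{2s})\|q(t')\|_{s,N}^2
+C\sigma^{-1}(\Lambda N)^{2s},\label{tail}\\
\|q(t)\|_0^2&\le CA^{-1}\|q(t')\|_0^2+C(\sigma^{-1}+N^2).\label{L2}
\end{align}
\end{lmm}
\begin{proof}
Let $E=\|w_+\|_0^2+\|w_-\|_0^2\approx|q|_\kappa^2$ and
$\mathcal R=(4\kappa^2-\px^2)^{-1}$. By \eqref{en} and Lemma \ref{gardner},
\[\big|E'-4\ip{Gh}{\mathcal Rq}\big|\le C\|h\|_{-1}E .\]
Since $[G,\mathcal R]=\mathcal R[G,\px^2]\mathcal R$, and $[G,\px^2]$ is bounded
from $H^1$ to $L^2$,
\[\ip{Gh}{\mathcal Rq}=\ip h{\mathcal RGq}+\ip h{[G,\mathcal R]q}
\le-a|P_{>N}Gq|_\kappa^2+C\kappa^{-1}|h|_\kappa|q|_\kappa .\]
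Thus $E'+4a|P_{>N}Gq|_\kappa^2\le C\|h\|_{-1}(E+\kappa^{-2})$. By \eqref{H} and
Gronwall's lemma,
\begin{equation}\label{diss}
|q(t)|_\kappa^2+\int_{t'}^ta|P_{>N}Gq|_\kappa^2
\le C\big(|q(t')|_\kappa^2+\kappa^{-2}\big).
\end{equation}
Integrating in the parameter by means of \eqref{nu} gives \eqref{mono}. It also
gives \eqref{cost}, because $\|h\|_s\le C\|h\|_{s,N}$ when $h=P_{>N}h$.

Now let $I=(t',t)$ have length $\sigma$ and let $a=A/\sigma$. Apply
\eqref{diss} from each time in $I$ to the time $t$, average over $I$, and use
\eqref{obs}:
\[|q(t)|_\kappa^2\le\frac C\sigma\int_I|q|_\kappa^2+C\kappa^{-2}
\le\frac C\sigma\int_I|Gq|_\kappa^2+\frac C{\sigma\kappa^2}.\]
Split $Gq$ at the frequency $N$, and bound the high part by \eqref{diss}. We get
\begin{equation}\label{step}
|q(t)|_\kappa^2\le\frac CA|q(t')|_\kappa^2
+\frac C{\kappa^2}\Big(\frac1\sigma+\sup_I\|P_{\le N}Gq\|_0^2\Big).
\end{equation}
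By \eqref{a1}, the supremum is at most $CN^2$. Multiplying \eqref{step} by
$4\kappa^2$ and letting $\kappa\to\infty$ proves \eqref{L2}. By \eqref{mono},
the supremum is also at most
\[CN^{-2s}\sup_I\|q\|_{s,N}^2\le CN^{-2s}\|q(t')\|_{s,N}^2+C .\]
Integrating \eqref{step} against $\nu_{\Lambda N}$ proves \eqref{tail}.
\end{proof}

We next steer smooth states with a small high-frequency tail into a fixed
compact set. Neither this set nor the cost in $H^s$ depends on the $L^2$ norm of
the state.

\begin{prpstn}\label{round}
Let $R>0$, $\mu\in\R$ and $\tau,\delta\in(0,1)$. There are $\varepsilon>0$ and
$N_*\ge\kappa_0$ such that, for each $N\ge N_*$, there is a compact set
$\mathcal P\subset L^2$ of trigonometric polynomials with the following
property. For every $L>0$, on the set of smooth $q_0$ satisfying
\begin{equation}\label{adm}
[q_0]=\mu,\qquad\|q_0\|_{-1}\le R,\qquad\|q_0\|_{s,N}\le\varepsilon,\qquad
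\|q_0\|_0\le L,
\end{equation}
there is a map $q_0\mapsto h\in L^2(0,\tau;L^2)$, continuous for the $L^2$
topology, such that $\|h\|_{L^2(0,\tau;H^s)}\le\delta$ and $q(\tau)\in\mathcal P$.
\end{prpstn}
\begin{proof}
With $C$ as in Lemma \ref{damp}, choose $\Lambda\ge2$ and then $A\ge1$ so that
\[\Lambda^{2s}\le\tfrac1{16},\qquad C(A^{-1}+\Lambda^{2s})\le\tfrac18,\qquad
CA^{-1}\le\tfrac12\Lambda^{-2}.\]
Let $N\ge\max(\kappa_0,\tau^{-1/2})$, and put $N_j=\Lambda^jN$ and
$\sigma_j=2^{-j-3}\tau$. A \emph{step of index $j$} consists in applying
\eqref{fb} during the time $\sigma_j$, with gain $A/\sigma_j$ and threshold
$N_j$. Choose an integer $J\ge1$ with $2^J\ge L^2$, and perform the steps of
indices
\[0,\ 1,\ \dots,\ J-1,\ J,\ J-1,\ \dots,\ 1,\ 0 .\]
Their total duration is at most $\tau/2$.

\medskip\noindent{\sc Claim 1.} \emph{If $\varepsilon$ is small and $N$ is large,
independently of $L$, then \eqref{H} holds during these steps and their total
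cost in $L^2_tH^s$ is at most $\delta/2$.}

We work on the largest initial time interval on which
$\int\|h\|_{-1}\,dt\le1$, so that Lemma \ref{damp} applies. Let $e_j$ be the
value of $\|q\|_{s,N_j}^2$ at the beginning of the first step of index $j$. By
\eqref{tail},
\[e_{j+1}\le\tfrac18e_j+C\tau^{-1}N^{2s}8^{-j}.\]
Hence $e_j+N_j^{2s}\le C4^{-j}\gamma$, where
$\gamma=\varepsilon^2+\tau^{-1}N^{2s}$. By \eqref{mono}, the bound
$\|q\|_{s,N_j}^2\le C4^{-j}\gamma$ persists at all later times. By \eqref{cost},
each step of index $j$, complete or not, contributes at most
$CA\tau^{-1}2^{-j}\gamma$ to $\int\|h\|_s^2\,dt$. So
\[\int\|h\|_s^2\,dt\le CA\tau^{-1}\gamma\le\delta^2/4\]
if $\varepsilon$ is small and $N\ge N_*$ is large. In particular
$\int\|h\|_{-1}\,dt\le1/2$. The interval under consideration must therefore
contain all the steps, and the claim follows.

\medskip\noindent{\sc Claim 2.} \emph{After the last step, $\|q\|_0\le CN$.}

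Since $\sigma_j^{-1}\le8N_j^2$, \eqref{L2} shows that a step of index $j$ takes
$\|q\|_0^2$ from a value $\ell$ to at most
$\frac12\Lambda^{-2}\ell+C_2N_j^2$, for some $C_2\ge1$. After the step of index
$J$, we thus have
\[\|q\|_0^2\le2^{-J}L^2+2C_2N_J^2\le3C_2N_J^2 .\]
In the second half of the sequence, if $\|q\|_0^2\le3C_2N_{j+1}^2$ before the
step of index $j$, then $\|q\|_0^2\le(\frac32+1)C_2N_j^2$ after it. The claim
follows by induction.

\medskip
Finally, choose a time $\tau'\le\tau/2$ for which Proposition \ref{pert}(i)
applies in $L^2$ to the ball of radius $CN$. Let the solution evolve freely until
the time $\tau-\tau'$, which preserves its $L^2$ norm. Then apply that
proposition with a frequency threshold $N'$. The control has only frequencies
larger than $N'$, so its norm in $L^2_tH^s$ is at most $C(N')^s(\tau')^{-1/2}N$.
This is at most $\delta/2$ if $N'$ is large. The final state is a trigonometric
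polynomial of degree at most $N'$ and of norm at most $CN$. These polynomials
form the set $\mathcal P$, which does not depend on $L$. For fixed $L$, the
control is produced by finitely many operations, each continuous in $L^2$.
\end{proof}

\medskip
\noindent{\bf Proof of Theorem \ref{rough}:}
Let $C_1$ and $\kappa_0$ be the constants in \eqref{a1} for the radius
$\|q_0\|_{-1}$. Put $t_k=2^{-k}T$. We shall apply Proposition \ref{round} on each
interval $[t_{k+1},t_k]$, with $R=C_1$ and with a number $\delta_k$ defined
inductively.

Start with $\delta_0=1/2$. Given $\delta_k$, the proposition provides
$\varepsilon_k$ and a threshold. Choose $N_k\ge\kappa_0$ above this threshold and
such that $C_1\|q_0\|_{s,N_k}\le\varepsilon_k/2$. Let $\mathcal P_k$ be the
corresponding compact set, and put
\[\delta_{k+1}=\min\big(\delta_k/2,\ \varepsilon_k/(4C_1)\big).\]
Then $\sum_{j\ge k}\delta_j\le2\delta_k\le1$. Let $L_k>0$ be a bound for the
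$L^2$ norm on $\mathcal P_{k+1}$.

For each $n$, we construct a controlled trajectory $q^n$ on $[t_{n+1},T]$ with
$q^n(t_{n+1})=P_{\le n}q_0$. On $[t_{n+1},t_n]$ we use the control given by
Proposition \ref{round} with $L=1+\|P_{\le n}q_0\|_0$. On $[t_{k+1},t_k]$, for
$k=n-1,\dots,0$, we use the control given by the proposition with $L=L_k$; this
map does not depend on $n$. The conditions \eqref{adm} hold at each stage.
Indeed, they hold at time $t_{n+1}$. For $k<n$, the state $q^n(t_{k+1})$ belongs
to $\mathcal P_{k+1}$, and \eqref{a1} gives $\|q^n(t_{k+1})\|_{-1}\le C_1$ and
\[\|q^n(t_{k+1})\|_{s,N_k}\le C_1\big(\|q_0\|_{s,N_k}+2\delta_{k+1}\big)
\le\varepsilon_k .\]

By compactness and a diagonal extraction, we may assume that $q^n(t_{k+1})$
converges in $L^2$ for every $k$. The limit lies in $\mathcal P_{k+1}$ and
satisfies \eqref{adm}. Consequently, for every $k$, the controls converge in
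$L^2(t_{k+1},t_k;L^2)$ and the solutions converge in $C([t_{k+1},t_k];L^2)$. We
obtain a solution $(q,h)$ of \eqref{q} on $(0,T]$ with the stated regularity for
positive times, such that
\[q(T)\in\mathcal P_0,\qquad\|h\|_{L^2(0,T;H^s)}\le\sum_k\delta_k\le1 .\]

It remains to show that $q(t)\to q_0$ in $H^s$ as $t\to0$. Apply \eqref{a1} and
\eqref{a2} to $q^n$ and let $n\to\infty$. For $0<t\le t_k$ and
$\kappa\ge\kappa_0$, we get
\[\|q(t)\|_{s,\kappa}\le C(\|q_0\|_{s,\kappa}+\delta_k),\qquad
|\ip{q(t)-q_0}\zeta|\le C_\zeta(|q_0|_\kappa+\kappa^2t+\delta_k).\]
Let $t\to0$, then $k\to\infty$, and then $\kappa\to\infty$ in the second
inequality. This shows that each Fourier coefficient of $q(t)$ converges to that
of $q_0$. The first inequality then gives, for every $\kappa\ge\kappa_0$,
\[\limsup_{t\to0}\|q(t)-q_0\|_s
=\limsup_{t\to0}\|P_{>\kappa}(q(t)-q_0)\|_s\le C\|q_0\|_{s,\kappa}.\]
The right-hand side tends to $0$ as $\kappa\to\infty$. This proves Theorem
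\ref{rough}, and with it Theorem \ref{main}.\qed

\end{document}
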